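\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ng}{N_{\mathrm{glob}}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
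\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{examples}[lemma]{Examples}

\begin{document}

\title{Solvable number fields with prescribed norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite solvable group. We count the $G$-extensions of a number field from which finitely many given elements are global norms, ordered by the product of the ramified primes. We prove a lower bound for every such $G$, and an asymptotic formula of the same order for every nilpotent $G$. We also show that the first such extension has polynomially bounded ramification. For abelian $G$ the asymptotic formula is a theorem of Frei, Loughran and Newton.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a number field $k$, a finite group $G$ and a finitely generated subgroup $\cA\subset k^*$. Is there a Galois extension $K/k$ with group $G$ such that $\cA\subset N_{K/k}K^*$? If so, how soon does the first one appear, and how many are there? For abelian $G$, Frei, Loughran and Newton \cite[Thms.~1.1, 1.4]{FLN} proved existence by finding an asymptotic formula. This paper treats solvable groups. We begin with a bound for the first extension. Write $q_v$ for the norm of a finite place $v$, and $q(S)$ for the product of $q_v$ over the finite places in $S$.

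\begin{theorem}\label{thm:existence}
For $G$ solvable and $r\geq0$ there is a constant $C=C(k,G,r)$ with the following property. Suppose that $S$ is a finite set of places and that $\cA$ is generated by $r$ $S$-units. Then $\cA\subset N_{K/k}K^*$ for some Galois extension $K/k$ with group $G$ which is completely split at $S$ and ramified at no more than $C$ places, each of norm at most $(2q(S))^C$.
\end{theorem}

The main results concern the number of such extensions. As in \cite{FLN}, a \emph{$G$-extension} is a continuous surjection $\varphi:\Gamma=\Gal(\bar k/k)\to G$, and $K_\varphi$ is the field that it cuts out. Let $\Phi(\varphi)$ be the product of $q_v$ over the finite places ramified in $K_\varphi$, and put
\[
\Ng(k,G,\cA,B)=\#\{\varphi:\Phi(\varphi)\leq B,\ \cA\subset N_{K_\varphi/k}K_\varphi^*\}.
\]
Let $n=|G|$ and $k_d=k(\mu_d,\sqrt[d]{\cA})$. For non-abelian $G$ the rate of growth depends on how $K_\varphi$ meets $k_n$, so we record this.

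\begin{definition}\label{def:varpi}
A \emph{type} is a subgroup $\Theta\subset G\times\Gal(k_n/k)$ which surjects onto both factors. The type of a $G$-extension is the image of $\Gamma$. A type \emph{occurs} if it is the type of some $\varphi$ with $\cA\subset N_{K_\varphi/k}K_\varphi^*$.

Put $N_\Theta=\Theta\cap G$. A triple $(s,\gamma,g)$ with $(s,\gamma)\in\Theta$ and $1\neq g\in N_\Theta$ is \emph{admissible} if $sgs^{-1}=g^{\cyc(\gamma)}$ and $\gamma$ fixes a $|g|$-th root of each element of $\cA$. Here $\cyc$ is the cyclotomic character and $|g|$ is the order of $g$. We set
\[
\varpi(\Theta)=\frac{\#\{\text{admissible triples}\}}{|\Theta|},\qquad
\varpi(k,G,\cA)=\max_{\Theta\text{ occurs}}\varpi(\Theta).
\]
We write $\Ng(\Theta,B)$ for the contribution of the type $\Theta$ to $\Ng(k,G,\cA,B)$.
\end{definition}

Types with $N_\Theta=1$ account for only finitely many extensions.

\begin{theorem}\label{thm:lower}
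Suppose that $G$ is solvable. Then the full type $G\times\Gal(k_n/k)$ occurs. For every type $\Theta$ which occurs and has $N_\Theta\neq1$, and all large $B$,
\[
\Ng(\Theta,B)\gg B(\log B)^{\varpi(\Theta)-1}.
\]
\end{theorem}

\begin{theorem}\label{thm:global}
Suppose that $G\neq1$ is nilpotent. For every $\Theta$ as in Theorem \ref{thm:lower} there is $c_\Theta>0$ such that $\Ng(\Theta,B)\sim c_\Theta B(\log B)^{\varpi(\Theta)-1}$. Consequently, for some $c>0$,
\[
\Ng(k,G,\cA,B)\sim cB(\log B)^{\varpi(k,G,\cA)-1}.
\]
\end{theorem}

For abelian $G$ we have $\varpi(\Theta)=\sum_{1\neq g\in N_\Theta}[k_{|g|}:k]^{-1}$, which is largest for the full type. The proof allows $\Phi$ to be altered at finitely many places, so it applies to the conductor too. Thus Theorem \ref{thm:global} contains \cite[Thm.~1.4]{FLN}.

Beyond abelian groups, earlier work on prescribed norms concerns existence. Harpaz and Wittenberg \cite[Cor.~1.6]{HW} proved it for supersolvable $G$ by descent. Demeio \cite{Dem} has since extended their descent theorem to solvable groups. We therefore claim no credit for bare existence: the contribution here is the bound and the counts. For the problem without norm conditions, see Wood \cite{Woo} for abelian groups, \cite{AB,Han,KP1} for various nilpotent groups, and \cite{LS} for general predictions. Koymans and Pagano \cite{KP2} showed that cyclotomic subfields can raise the power of $\log B$ in this ordering. Our types allow for the same effect.

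We do not prove a matching upper bound for solvable groups that are not nilpotent. For the dihedral group of order $2\ell$, with $\ell$ an odd prime, such a bound would imply that the $\ell$-torsion in the class groups of quadratic fields of discriminant up to $B$ has mean size $(\log B)^{O(1)}$.

\begin{examples}\hfill
\begin{enumerate}
\item Let $k=\QQ$, $G=Q_8$ and $\cA=\langle-1\rangle$. The full type has $\varpi=\frac12+\frac34$. A field from which $-1$ is a norm is real here, so the only other possible intersection with $k_8=\QQ(\mu_{16})$ is $\QQ(\sqrt2)$, and this gives $\varpi=1$. Hence $\Ng\sim cB(\log B)^{1/4}$.
\item Let $k=\QQ$, $G=S_3$ and $\cA=\langle7\rangle$. The full type has $\varpi=\frac12+\frac23=\frac76$. The number $7$ is everywhere locally a norm from $\QQ(\mu_3,\sqrt[3]{71})$, hence a norm by Lemma \ref{lem:knot}. The type of this field has $\varpi=\frac43$, so $\Ng\gg B(\log B)^{1/3}$. Thus the maximum in Definition \ref{def:varpi} need not be attained at the full type.
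\end{enumerate}
\end{examples}

\subsection{Methodology and structure of the paper}
Section \ref{sec:prelim} contains a criterion for global norms and two forms of the Chebotarev theorem. The criterion leads us to work with a central extension of $G$, an idea going back to Scholz (see \cite{Jeh}).

The main technical result is Proposition \ref{prop:lift}. We fix the local behaviour at many places and climb a chief series, adding three ramified places at each step. These places must remove the obstructions to all later steps. We measure those obstructions by a relative form of Kim's arithmetic Chern--Simons invariant \cite{Kim}, which has a linear, a bilinear and a trilinear part. Controlling the decomposition groups of new primes through their mutual residue symbols is Shafarevich's device (see \cite[Ch.~IX]{NSW}). Removing a trilinear obstruction by prescribing R\'edei symbols on a grid is due to Demeio \cite{Dem}, using a counting principle of Smith \cite{Smi}. We need to do both while losing only a constant factor, uniformly in the fixed places.

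In \S\ref{sec:upper} we prove an upper bound for nilpotent groups which is sharp up to $(\log B)^\varepsilon$. As in \cite{KP1}, extensions are parametrised by their inertia. In \S\ref{sec:proofs} we deduce the three theorems.

\subsection{Notation and conventions}
Each place $v$ comes with an extension to $\bar k$ and a decomposition group $\Gamma_v$. For finite $v$, let $\sigma_v\in\Gamma_v$ lift Frobenius and let $\tau_v$ lift the generator of tame inertia determined by a fixed compatible system of roots of unity. The maximal extension of $k$ unramified outside $T$ is $k_T$, with group $\Gamma_T$. Cochains are continuous and normalised. We put $X^\vee=\Hom(X,\QQ/\ZZ)$ and $\mathbf e(x)=e^{2\pi ix}$.

From now on $S$ contains the archimedean places and those dividing $2n\operatorname{disc}(k)$, and $\cA$ consists of $S$-units. A homomorphism $\psi$ from $\Gamma_v$ to a finite group is \emph{admissible} if $\cA$ consists of norms from the field it cuts out. In a tame extension of ramification index $e$, a unit is a norm exactly when its residue is an $e$-th power. So for $v\notin S$, the ramified admissible $\psi:\Gamma_v\to G$ compatible with a type $\Theta$ correspond to the admissible triples $(\psi(\sigma_v),\sigma_v|_{k_n},\psi(\tau_v))$.

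\section{Norms and primes}\label{sec:prelim}

The first lemma is a form of Tate's description of the failure of the Hasse norm principle.

\begin{lemma}\label{lem:knot}
Let $K/k$ be Galois with group $G$, and let $\cH\subset\HH^2(G,\QQ/\ZZ)$ consist of the classes vanishing on all decomposition groups. Each $b\in\cH$ is the transgression of a $G$-invariant character $\xi_b$ of $\Gamma_K=\Gal(\bar k/K)$, whose restriction to $\Gamma_K\cap\Gamma_v$ extends to a character $\xi_{b,v}$ of $\Gamma_v$. An everywhere local norm $\alpha\in k^*$ is a global norm if and only if
\[
\sum_v\xi_{b,v}(\rec_v\alpha)=0\quad\text{for all }b\in\cH.
\]
\end{lemma}

\begin{proof}
As $\HH^2(\Gamma,\QQ/\ZZ)=0$, transgression identifies $\HH^2(G,\QQ/\ZZ)$ with the invariant characters of $\Gamma_K$ modulo those that extend to $\Gamma$. Such a character extends locally at $v$ exactly when its class vanishes on the decomposition group.

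Let $C_K$ be the idele class group. Evaluation pairs $\widehat\HH{}^{-1}(G,C_K)$ with $\HH^2(G,\QQ/\ZZ)$. A character killing the kernel of the norm on $C_K$ extends to $\Gamma$, and the two groups have the same order by Tate's theorem, so the pairing is perfect. By local class field theory, the annihilator of the ideles of norm one is $\cH$. Now write $\alpha=N_{K/k}y$ with $y$ an idele. Then $\alpha$ is a global norm if and only if the class of $y$ in $\widehat\HH{}^{-1}(G,C_K)$ comes from an idele of norm one. The displayed sum is $\xi_b(y)$.
\end{proof}

\begin{lemma}\label{lem:linnik}
Given $k$ and $d$, there are a constant $C$ and rational primes $p_0(x)$, which depend only on $\lfloor\log\log x\rfloor$ and tend to infinity, with the following property. Let $T\supset S$ and $x\geq q(T)^C$. Let $k\subset K\subset F\subset k_T$, where $[K:k]\leq d$, the extension $F/K$ is Galois, and $\Gal(F/K)$ has a central subgroup of index and exponent at most $d$. Let $\mathfrak c$ be a conjugacy class of $\Gal(F/K)$.

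Then at least $x^{2/3}$ places of $K$ have degree one over $k$, norm in $(x,2x]$ and Frobenius class $\mathfrak c$. If $T$ has no place above $p_0(x)$, their number is $\asymp|\mathfrak c|x/([F:K]\log x)$.
\end{lemma}

\begin{proof}
The central subgroup and an element of $\mathfrak c$ generate an abelian subgroup. Its fixed field has bounded degree. The discriminant of that field and the conductors of the characters of the subgroup are $q(T)^{O(1)}$, and so is $[F:K]$. In this situation Thorner and Zaman \cite[Thm.~1.4]{TZ} show that the number of places of norm up to $x$ in the class $\mathfrak c$ is
\[
\frac{|\mathfrak c|}{[F:K]}\bigl(\Li(x)-\theta\Li(x^{\beta})\bigr)(1+\epsilon),
\]
where $|\epsilon|$ is as small as we like for $C$ large. Here $\theta=0$ unless a real character of the subgroup has an exceptional zero $\beta$, in which case $\theta=\pm1$. Stark's bound $1-\beta\geq q(T)^{-O(1)}$ \cite{Sta} gives the first assertion.

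The second follows unless $1-\beta\leq3/\log x$. In that case $\beta$ is a zero of the zeta function of a quadratic field contained in $F$ \cite[Lem.~8]{Sta}, of discriminant $x^{O(1/C)}$. By the Landau--Page theorem, each value of $\lfloor\log\log x\rfloor$ allows at most one such quadratic field. Let $p_0(x)$ be its largest ramified prime, or any prime exceeding $\log\log x+1$ if there is no such field. A given field is exceptional only for bounded $x$.
\end{proof}

For the next lemma fix $d,U\geq1$ and $0<\varepsilon<1$, and put $z=\exp((\log B)^\varepsilon)$. Call a set $T$ of places of norm at most $2B$ \emph{regular} if, for each Galois extension of $k$ of degree at most $d$ inside $k_{S\cup T}$, the Chebotarev theorem holds for $z\leq x\leq2B$ with error at most $x(\log B)^{-U}$.

\begin{lemma}\label{lem:regular}
For each fixed $C\geq1$ we have $\sum_{T\text{ not regular}}C^{|T|}/q(T)\ll(\log B)^{-U}$.
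\end{lemma}

\begin{proof}
The sets with $|T|>\log B$ contribute at most $2^{-\log B}(\log B)^{O(1)}$. For the others, the discriminants involved have logarithm $O((\log B)^2)$. It suffices to bound the sum over primes of each faithful irreducible character of each non-trivial Galois subextension $F$. Let $D_F$ be the product of the norms of the ramified primes of $F$.

If $D_F\leq(\log B)^{U'}$, the effective Chebotarev theorem and Siegel's theorem suffice. For larger $D_F$ we use a theorem of Lemke Oliver and Smith \cite[Thm.~1.9]{LOS}. It implies that the character sums are $O(xe^{-c\sqrt{\log x}})$ for $x\geq(\log D_F)^{O(1)}$, outside a family which has $O(D^{1/2})$ members with $D_F\leq D$, for every $D$. The sets $T$ admitting such a member contribute $\ll(\log B)^{C-U'/3}$. Take $U'$ large.
\end{proof}

\section{Lifting with local conditions}\label{sec:lift}

\subsection{Statement of the result}
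Let $\tilde G$ be a solvable group whose order divides a power of $n$. Let $\tilde N$ be a normal subgroup, and fix a surjection $\Gal(k_n/k)\to\tilde G/\tilde N$. Put $m=2n|\tilde G|$, and let $\mu$ be the group of roots of unity of order dividing a power of $m$, written additively. Define
\[
\Delta=\Gal(k_m(\mu)/k),\qquad E=\tilde G\times_{\tilde G/\tilde N}\Delta.
\]
Let $H=E/N$, where $N\subset\tilde N$ is normal in $\tilde G$. The relative cohomology group $\HH^3(H;E)$ consists of pairs $\beta=(\omega,t)$ with $\omega\in Z^3(H,\mu)$, $t\in C^2(E,\mu)$ and $dt=\omega$, modulo the pairs $(ds,s+dr)$. By the Hochschild--Serre spectral sequence it is an extension of a subgroup of $\HH^2(N,\mu)$ by $\HH^1(H,\Hom(N,\mu))$, so it is finite. We use the same notation when several groups map to $H$, with one cochain $t$ for each.

For finite $T\supset S$, let $\Pi_T$ be the free profinite product of $\Gamma$ and the free group on symbols $\mathsf x_u$, $u\in T$. It maps to $\Delta$ by $\mathsf x_u\mapsto1$, and has the same cohomology as $\Gamma$ in degrees at least $2$. Put $D_u=\mathsf x_u\Gamma_u\mathsf x_u^{-1}\cong\Gamma_u$ for $u\in T$, and $D_v=\Gamma_v$ otherwise. The extra generators let us prescribe local homomorphisms exactly, rather than up to conjugacy.

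A \emph{lift to $H$ on $T$} is a homomorphism $\varphi:\Pi_T\to H$ over $\Delta$, unramified outside $T$, together with \emph{markings} $\psi_u:D_u\to E$ lifting $\varphi|_{D_u}$ for $u\in T$. As $\HH^3(\Gamma,\mu)=0$, we may write $\varphi^*\omega=dc$ and define
\begin{equation}\label{eq:pairing}
\pair\varphi\beta=\sum_v\inv_v(t_v-c|_{D_v})\in\QQ/\ZZ.
\end{equation}
The \emph{local cochain} $t_v$ is $\psi_v^*t$ at a marked place. Elsewhere it is any unramified cochain with coboundary $\varphi^*\omega|_{D_v}$. Since $\HH^2(\widehat\ZZ,\mu)=0$, and by global reciprocity, the sum is finite and depends only on the lift and the class of $\beta$.

We shall choose finitely many cochains, always independently of $T$ and $\varphi$. These include cochains witnessing the identities between cohomology classes that we use. Fix a finite Galois extension $L/k$ with $k_m\subset L\subset k_m(\mu)$, so large that they all take values in $L$ and factor through the quotient by $\Delta_L=\Gal(k_m(\mu)/L)$. Write $H_L=H/\Delta_L$. At places split in $L$ we may then ignore the component in $\Delta$, and use finite groups for markings. Every homomorphism from $\Gamma_v$ to $\tilde G$ is admissible at such a place.

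A lift is \emph{unobstructed} if $\pair\varphi\cdot=0$ on $\HH^3(H;E)$ and $T\setminus S$ contains distinguished \emph{spare places} $u_g$, one for each $1\neq g\in\tilde N$. We require that $u_g$ splits in $L$ and that its marking maps both $\Gamma_{u_g}$ and its inertia group onto $\langle g\rangle$.

\begin{proposition}\label{prop:lift}
Let $A=N'/N$ be a chief factor of $\tilde G$ with $N'\subset\tilde N$, and put $H=E/N$ and $\bar H=E/N'$. There is a constant $C$ with the following property. Let $\bar\varphi$ be an unobstructed lift to $\bar H$ on $T$, and let $x_1\geq q(T)^C$, $x_2\geq x_1^C$, $x_3\geq x_2^C$.

Then there is an unobstructed lift $\varphi$ to $H$ above $\bar\varphi$, on a set $T\cup\{v_1,v_2,v_3\}$, with the same markings on $T$ except at the spare places. The $v_i$ split in $L$, satisfy $x_i<q_{v_i}\leq2x_i$, and may be taken outside any given set of bounded size. If $T$ has no place above any $p_0(x_i)$, the number of homomorphisms $\varphi$ so obtained is $\gg\prod_ix_i/\log x_i$.

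The constants depend only on $k$ and on the group-theoretic data $E,N,N',\mu,\Delta_L$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{Duality}\label{sec:duality}
The group $A$ is a simple $\FF_p[\bar H]$-module for some prime $p$. Fix $0\neq a\in A$. The image of the inertia groups at the spare places meets every conjugacy class of $\tilde N/N'$. A proper subgroup cannot do so, and hence $\bar\varphi:\Gamma\to\bar H_L$ is onto. Let $K$ be the field it cuts out, and call a place \emph{split} if it lies outside $T$ and splits completely in $K$. Below, $T'$ is obtained from $T$ by adding finitely many split places. Let $\cC_{T'}$ be the Galois group of the maximal elementary abelian $p$-extension of $K$ in $k_{T'}$.

Let $M$ be a finite $\FF_p[\bar H_L]$-module and $M^*=\Hom(M,\mu_p)$. Since $\mu_{2p}\subset K$, we can identify $\mu_p$ with $\frac1p\ZZ/\ZZ$ so that, at every split place,
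\begin{equation}\label{eq:tame}
\inv_v(c\cup y)=\pair{c(\tau_v)}{y(\sigma_v)}-\pair{c(\sigma_v)}{y(\tau_v)}
\end{equation}
for homomorphisms $c:\Gamma_v\to M$ and $y:\Gamma_v\to M^*$.

Let $\cZ(M)$ be the group of cocycles $c:\Pi_T\to M$ which vanish on $D_u$ for $u\in T$ and whose other ramified places are split. Let $\cZ_{T'}(M)$ be the subgroup of those which vanish at $T'$ and are unramified outside $T'$. Suppose that $b\in Z^2(\Pi_T,M^*)$, and that one of $b,c$ vanishes identically at each place where either ramifies. We then define $[c,b]$ by \eqref{eq:pairing} for the cocycle $c\cup b$, with local cochain $0$ at those places and at $T$.

We use the following facts. The first follows from $c\cup dy=-d(c\cup y)$ and \eqref{eq:tame}. The others are Poitou--Tate duality and the associated formula for orders of Selmer groups \cite[Ch.~VIII]{NSW}.
\begin{enumerate}
\item[(D1)] If $b=dy$ with $y$ unramified outside $T'$, and $c$ vanishes at $T'$, then $[c,b]=\sum_{v\notin T'}\pair{c(\tau_v)}{y(\sigma_v)}$.
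\item[(D2)] Suppose that $b$ is unramified outside $T'$, vanishes at $T'\setminus T$, and satisfies $[\cZ_{T'}(M),b]=0$. Then $b=dy$ with $y$ unramified outside $T'$. (Pairing with cocycles trivial on $\Gamma$ shows that $b$ is locally trivial at $T$. What remains is the duality of Tate--Shafarevich groups.)
\item[(D3)] $|\cZ_T(A)|=|\HH^1(\Gamma_T,A^*)|\,|A|/|\HH^0(\Gamma,A^*)|$.
\item[(D4)] Let $a_v\in M$ be given at finitely many split places outside $T'$. Some $c\in\cZ(M)$ vanishes at $T'$, has $c(\tau_v)=a_v$, and is unramified elsewhere, if and only if $\sum\pair{a_v}{x(\sigma_v)}=0$ for all $x\in\HH^1(\Gamma_{T'},M^*)$.
\item[(D5)] There is a character $o$ of $\HH^1(\Gamma_T,A^*)$ with the following property. Given $a_v\in A$ at finitely many split places, some $\varphi:\Pi_T\to H$ above $\bar\varphi$ respects the markings, has $\varphi(\tau_v)=a_v$, and has no other ramification outside $T$, if and only if $\sum\pair{a_v}{x(\sigma_v)}=o(x)$ for all $x$.
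\end{enumerate}
To describe $o$, choose a cochain $s_A:H\to A$ with $s_A(a'h)=a'+s_A(h)$ for $a'\in A$. Then $\theta=ds_A$ is inflated from $\bar H$, and $o$ is the class of $\bar\varphi^*\theta$ with the local trivialisations given by the markings. Hence
\begin{equation}\label{eq:betax}
o(x)=\pm\pair{\bar\varphi}{\beta_x}\quad\text{for }x\in\HH^1(\bar H_L,A^*),\qquad\text{where }\beta_x=(\theta\cup x,s_A\cup x).
\end{equation}

\subsection{Linear classes}\label{sec:linear}
Let $W$ be an abelian normal subgroup of a group $P$, acting trivially on $\mu$. Let $\Fil^j$ consist of the cochains on $P$ which depend on their last $j$ arguments only modulo $W$. This is the Hochschild--Serre filtration \cite{HS}: we have $E_1^{j,i}=C^j(P/W,\HH^i(W,\mu))$, and $d_1$ is the usual differential. Cochains in $\Fil^1$ vanish on $W$. For a $3$-cocycle $\omega\in\Fil^2$, the cocycle identity gives
\begin{equation}\label{eq:affine}
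\omega(wh_1,h_2,h_3)=\omega(h_1,h_2,h_3)+\pair{w}{h_1b(h_2,h_3)}\qquad(w\in W),
\end{equation}
where $b(h_2,h_3)=\omega(\cdot,h_2,h_3)|_W$ is a $2$-cocycle of $P/W$. We identify $\HH^2(W,\mu)$ with the alternating forms on $W$.

Take $(P,W)=(H,A)$. Choose a finite group $\cB$ of tuples $(\omega,t,t_1,t_2,t_3)$ with $\omega\in\Fil^1$ which surjects onto $\HH^3(H;E,A,A,A)$. Each tuple determines a cocycle $\eta\in Z^1(\bar H,\HH^2(A,\mu))$, namely the class of $\omega$ in $E_1^{1,2}$. It also determines alternating forms $e_i$, the classes of the $t_i$.

A class is \emph{linear} if it has a representative $(\omega,t,0,0,0)$ with $\omega\in\Fil^2$. Choose a finite group $\cL$ of such representatives covering all linear classes. We pair $\cL$ with the homomorphisms in (D5), using local cochain $0$ at split places. By \eqref{eq:affine},
\begin{equation}\label{eq:twist}
\pair{c\varphi}\beta=\pair\varphi\beta+[c,b]\qquad(c\in\cZ(A),\ \beta\in\cL).
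\end{equation}
If $b=dy$ on $\bar H_L$, then $\omega+d(s_A\cup y)$ is inflated from $\bar H$, and $s_A\cup y$ vanishes on $A$. In that case $\beta$ comes from some $\bar\beta\in\HH^3(\bar H;E)$, and $\pair\varphi\beta=\pair{\bar\varphi}{\bar\beta}$.

For $i=1,2,3$ and $\ell\in\cC_T$, choose distinct split \emph{reference places} $r_i(\ell)$ with Frobenius $\ell$ and norm greater than $2x_3$.

\begin{lemma}\label{lem:linear}
There are $\gg|\cC_T|^3$ tuples $(\ell_1,\ell_2,\ell_3,\varphi_{\mathrm{ref}})$ such that $\varphi_{\mathrm{ref}}$ is as in \textup{(D5)}, with $a_v=a$ at the three places $r_i(\ell_i)$, and $\pair{\varphi_{\mathrm{ref}}}\cL=0$.
\end{lemma}

\begin{proof}
Put $Y=\Hom_{\bar H}(\cC_T,A^*)$. There is an exact sequence
\[
0\to\HH^1(\bar H_L,A^*)\to\HH^1(\Gamma_T,A^*)\to Y\xrightarrow{\ d\ }\HH^2(\bar H_L,A^*)\to\HH^2(\Gamma_T,A^*).
\]
Since $a$ generates $A$, each character of $Y$ equals $y\mapsto\pair a{y(\ell)}$ for exactly $|\cC_T|/|Y|$ elements $\ell$. By \eqref{eq:betax}, $o$ kills $\HH^1(\bar H_L,A^*)$. So (D5) gives some $\varphi_0$ with a single new ramified place $v_0$, where $\varphi_0(\tau_{v_0})=a$.

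By the remark after \eqref{eq:twist}, there is a character $\zeta$ of $\HH^2(\bar H_L,A^*)$ with $\pair{\varphi_0}\beta=\zeta(b)$ on $\cL$. Exactly $|\cC_T|^3/|Y|$ triples satisfy
\[
\pair a{y(\ell_1\ell_2\ell_3)}=\pair a{y(\sigma_{v_0})}-\zeta(dy)\qquad\text{for all }y\in Y.
\]
For each of them, (D4) gives $c$ such that $c\varphi_0$ has the required ramification. By (D1), the character $\zeta+[c,\cdot]$ kills $dY$. By (D2), we can make it zero by adding an element of $\cZ_T(A)$ to $c$. This can be done in at least $|\cZ_T(A)|/|\HH^2(\bar H_L,A^*)|$ ways, which is $\gg|Y|$ by (D3).
\end{proof}

Choose a finite quotient $H_0$ of $\bar H$ through which the actions on $A$ and $\mu_p$, all $\eta$ from $\cB$ and all $b$ from $\cL$ factor. Put $\Lambda=\FF_p[H_0]$. This choice is made before $L$ is fixed.

Fix a tuple from Lemma \ref{lem:linear}. Let $X_i$ be the set of pairs $\xi=(w,\chi)$ of the following kind. The place $w$ of $K$ is split, has norm in $(x_i,2x_i]$ and Frobenius $\ell_i$, and lies above neither an excluded place nor any $p_0(x_j)$. The cocycle $\chi\in\cZ(\Lambda)$ has $\chi(\tau_w)=1=-\chi(\tau_{r_i(\ell_i)})$ and no other ramification outside $T$. For each $w$, these $\chi$ form a coset of $\cZ_T(\Lambda)$, by (D4).

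For $\boldsymbol\xi\in X_1\times X_2\times X_3$ put
\[
\varphi_{\boldsymbol\xi}=(\chi_1a+\chi_2a+\chi_3a)\varphi_{\mathrm{ref}}.
\]
Outside $T$ it ramifies only at the $w_i$, where $\tau_{w_i}\mapsto a$. It still pairs trivially with $\cL$. Indeed $\Lambda^*$ is free, so the image of $b$ in $Z^2(H_0,\Lambda^*)$ is $dy$ for a cochain $y$ on $H_0$, and (D1) gives $[\chi_ia,b]=0$.

A homomorphism arises from $O(|\cZ_T(\Lambda)|^3)$ choices of tuple and $\boldsymbol\xi$. In view of Lemmas \ref{lem:linnik} and \ref{lem:linear}, it remains to show the following.
\begin{quote}
$(*)$ Some $\varphi_{\boldsymbol\xi}$ can be marked so as to be unobstructed. If $T$ avoids the $p_0(x_i)$, this holds for a proportion $\gg1$ of all $\boldsymbol\xi$.
\end{quote}

\subsection{Second differences}
Mark $w_i$ by the $i$-th copy of $A$, and let $f_1(\boldsymbol\xi)=\pair{\varphi_{\boldsymbol\xi}}\cdot\in\cB^\vee$.

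\begin{lemma}\label{lem:second}
There are homomorphisms $\rho_{ij}:\Lambda\to\cB^\vee$, for $i<j$, independent of $T$ and $\bar\varphi$, with the following properties.
\begin{enumerate}
\item Let $\xi_i,\xi_i'\in X_i$ and $\xi_j,\xi_j'\in X_j$ lie above four distinct places of $k$, and put $\chi=\chi_i-\chi_i'$. The corresponding second difference of $f_1$ is $\rho_{ij}(\chi(\sigma_{w_j})-\chi(\sigma_{w_j'}))$.
\item The values of $f_1$ lie in $\cR=\sum_{i<j}\rho_{ij}(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
View forms on $A$ as forms on $\Lambda$ through $\lambda\mapsto\lambda a$. The $H_0$-module of bilinear forms $\Lambda\times\Lambda\to\mu_p$ is free. An invariant form $Q$ is determined by $Q(1,\cdot)$, which can be arbitrary. So for $\beta\in\cB$ there is a unique form $Q_i$ with
\[
gQ_i-Q_i=\eta(g)\quad(g\in H_0),\qquad Q_i(1,\cdot)=e_i(1,\cdot).
\]
Define $\rho_{ij}(\lambda)(\beta)=(Q_i-e_j)(\lambda,1)$.

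(1) Let $P=(\Lambda\times\Lambda)\rtimes H$ and $W=\Lambda\times\Lambda\times A$. Pull cochains back to $P$ along $(\lambda,\lambda',h)\mapsto(\lambda a+\lambda'a)h$. Let $\pi,\pi'$ be the endomorphisms of $P$ killing the first and second copy of $\Lambda$, and let $\nabla$ be the idempotent $(1-\pi^*)(1-\pi'^*)$. A bilinear form on $\Lambda$ defines a $2$-cocycle on $W$, by cup product of the two coordinates. With this convention $\nabla t_l$ has the class of $e_l$, and $\nabla\omega$ has class $g\mapsto\eta(g)$ in $E_1^{1,2}$.

This last class is $d_1Q_i$. So there is $s\in C^2(P,\mu)$ such that $s|_W$ has the class of $Q_i$ and $\nabla\omega-ds\in\Fil^2$. By \eqref{eq:affine}, $\nabla$ kills cocycles in $\Fil^2$. Replacing $s$ by $\nabla s$, we get $\nabla\omega=ds$ and $s|_H=0$.

Put $\chi'=\chi_j-\chi_j'$. We may compute the second difference of \eqref{eq:pairing} using the pullback of $s$ as global cochain. The terms at $T$ and at unramified places vanish. A place in position $l$ contributes $\inv_v(e_l-Q_i)(\chi\cup\chi')$. By \eqref{eq:tame}, this vanishes in position $i$ by the choice of $Q_i$, and in the remaining position because $\chi,\chi'$ are unramified there. Position $j$ gives the stated value.

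(2) Suppose that $\beta$ is killed by $\cR$. Then $Q_1(\cdot,1)=e_3(\cdot,1)=Q_2(\cdot,1)$. The form $Q_1-Q_2$ is invariant, so $Q_1=Q_2=:Q$. We have
\[
Q(1,\cdot)=e_1(1,\cdot)=e_2(1,\cdot),\qquad Q(\cdot,1)=e_2(\cdot,1)=e_3(\cdot,1).
\]
Together with $gQ-Q=\eta(g)$, these show that $Q(g,\cdot)$ and $Q(\cdot,g)$ factor through $A$ for all $g\in H_0$. Thus $Q$ is a form on $A$.

Since $\eta(g)$ and $e_2$ are alternating, the sum of $Q$ and its transpose is invariant and vanishes on $(a,\cdot)$, so it is zero. Then $x\mapsto Q(x,x)$ is additive, equivariant and zero at $a$. Hence $Q$ is alternating.

We can therefore choose $s\in C^2(H,\mu)$ such that $s|_A$ has alternating form $Q$ and $\omega-ds\in\Fil^2$. The class of $t_i-s|_A$ is $e_i-Q$, which vanishes on $(a,\cdot)$. By \eqref{eq:tame} it contributes nothing at $w_i$. So $\beta$ has the same pairing with $\varphi_{\boldsymbol\xi}$ as the linear class $(\omega-ds,t-s,0,0,0)$, namely zero.
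\end{proof}

Suppose that $f_1(\boldsymbol\xi)=0$. Testing against classes with $\omega=t=0$ shows that $\varphi_{\boldsymbol\xi}(\Gamma_{w_i})=\langle a\rangle$. Fix $\tilde a\in N'$ above $a$. As $w_i$ splits in $L$, we can mark it by a homomorphism to $\langle\tilde a\rangle\subset E$, chosen to depend only on $\varphi_{\boldsymbol\xi}|_{\Gamma_{w_i}}$. Sending the three new generators $\mathsf x_{w_i}$ to $1$ makes $\varphi_{\boldsymbol\xi}$ a lift to $H$.

Since $\HH^2(\langle\tilde a\rangle,\mu)=0$, the two ways of marking $w_i$ give the same pairing. Hence
\begin{equation}\label{eq:stage1}
\pair{\varphi_{\boldsymbol\xi}}\beta=0\quad\text{for all }\beta=(\omega,t)\in\HH^3(H;E)\text{ with }\omega|_A\text{ a coboundary}.
\end{equation}

\subsection{Third differences}
We first deal with the restrictions of $\omega$ to cyclic subgroups.

\begin{lemma}\label{lem:cyclic}
Let $g\in N'\setminus N$. Suppose that $u$ splits in $L$, and that its marking maps $\Gamma_u$ and inertia onto $\langle g\rangle$. Multiplying the marking by an unramified $c:\Gamma_u\to\langle g^p\rangle$ changes $\pair\varphi\beta$ by an additive function of $c$. This function is zero if and only if $\omega$ is a coboundary on the image of $\langle g\rangle$ in $A$.
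\end{lemma}

\begin{proof}
Cyclic groups have trivial $\HH^2(\cdot,\mu)$. So the restriction of $\beta$ to $\HH^3(\langle g\rangle/\langle g^p\rangle;\langle g\rangle)$ has the form $\beta_x$ of \eqref{eq:betax}, for a homomorphism $x:\langle g\rangle/\langle g^p\rangle\to\Hom(\langle g^p\rangle,\mu)$. Moreover $x=0$ exactly when $\omega$ restricts to a coboundary. The change is $\inv_u(c\cup x)$. If $x\neq0$ then $x$ is ramified at $u$, so it pairs non-trivially with some unramified $c$.
\end{proof}

Let $\cB_0\subset\HH^3(H;E)$ consist of the classes for which $\omega$ is trivial on every cyclic subgroup of $A$. By Lemma \ref{lem:cyclic}, changes at the spare places alter $\pair\varphi\cdot$ by an arbitrary element of $\cB_0^\perp$. It is therefore enough to make the pairing vanish on $\cB_0$.

Let $\kappa(\beta):A^{\otimes3}\to\mu_p$ be the alternation of $\omega|_A$, an invariant trilinear form, and put $\cK=\kappa(\cB_0)$. The kernel of alternation on $\HH^3(A,\mu)\cong\HH^4(A,\ZZ)$ is the space $\mathrm{Sym}^2(A^\vee)$ of quadratic forms, which is detected on cyclic subgroups. So when $f_1(\boldsymbol\xi)=0$, \eqref{eq:stage1} shows that the pairing on $\cB_0$ is an element $f_2(\boldsymbol\xi)\in\cK^\vee$.

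\begin{lemma}\label{lem:third}
Let $\xi_i,\xi_i'\in X_i$ lie above six distinct places, with $f_1=0$ at all eight triples. Suppose that each $c_i=(\chi_i-\chi_i')a$ vanishes at the four places in the other two positions. Then, up to a universal sign, the third difference of $f_2$ is
\[
\kappa\longmapsto[c_3,\kappa(\cdot,c_1\cup c_2)].
\]
\end{lemma}

\begin{proof}
Pull $\omega$ back to $P=A^3\rtimes H$ by multiplication. Let $\nabla=\prod_i(1-\pi_i^*)$, where $\pi_i$ kills the $i$-th copy of $A$. By the K\"unneth formula, $\nabla$ kills $\HH^j(A^3,\mu)$ for $j\leq2$, and its image on $\HH^3(A^3,\mu)$ is the group of trilinear forms. By the spectral sequence for $A^3\subset P$, a class in $\nabla\HH^3(P,\mu)$ is determined by its trilinear form. For $\nabla\omega$ that form is $\pm\kappa(\beta)$.

So $\nabla\omega$ differs from the corresponding triple cup product by $ds$, and we may take $s=\nabla s$. Then $s$ vanishes on each subgroup $\pi_i(P)$. At each marked place some $c_i$ vanishes. The pullback of $s$ is therefore zero there, and the eight local cochains cancel in pairs. Only the cup product remains.
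\end{proof}

We absorb the sign into the definition of $\kappa(\beta)$.

\subsection{Choosing the places}
We now prove $(*)$. First we fix two patterns, independently of $T$.

There are an integer $m_0$ and maps $\lambda_{ij}:(\ZZ/m_0)^2\to\Lambda$ such that, for all $g_i:\ZZ/m_0\to\cR$, the function
\[
\sum_{i<j}\rho_{ij}(\lambda_{ij}(r_i,r_j))+\sum_ig_i(r_i)
\]
has a zero. Indeed, for random $\lambda_{ij}$ its values at the $m_0^2$ triples with $r_1+r_2+r_3=0$ are independent and uniform, and $|\cR|^{3m_0}(1-1/|\cR|)^{m_0^2}<1$ for large $m_0$. Subtracting $\lambda_{ij}(0,\cdot)$, we may assume that $\lambda_{ij}(0,\cdot)=0$.

Similarly there are $m_1=|\cR|m_2$ and $R:\{1,\dots,m_1\}^3\to\cK^\vee$ with the following property. On any product of three subsets of size $m_2$, the sum of $R$ and any three functions of two variables has a zero. A random $R$ fails with probability at most $2^{3m_1}|\cK|^{3m_2^2}(1-1/|\cK|)^{m_2^3}$, which is less than $1$ for large $m_2$.

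From each $X_i$ draw $m_0$ \emph{blocks}, each consisting of a \emph{leader} and $m_1$ numbered elements. All draws are uniform and independent. For $\xi$ in a block with leader $\xi^0$, put $c_\xi=(\chi_\xi-\chi_{\xi^0})a$. Let $\chi_i^*$ be the cocycle of the leader of block $0$ in $X_i$. Consider the following conditions.
\begin{enumerate}
\item[(a)] The places of $k$ drawn are distinct.
\item[(b)] If $i<j$, $\xi$ is in block $r$ of $X_i$, and $w$ is a place in block $r'$ of $X_j$, then $(\chi_\xi-\chi_i^*)(\sigma_w)=\lambda_{ij}(r,r')$.
\item[(c)] Each $\chi_\xi-\chi_{\xi^0}$ vanishes at all places drawn in earlier positions.
\item[(d)] For non-leaders $\xi_i\in X_i$ with numbers $n_i$, and all $\kappa\in\cK$, we have $[c_{\xi_3},\kappa(\cdot,c_{\xi_1}\cup c_{\xi_2})]=R(n_1,n_2,n_3)(\kappa)$.
\end{enumerate}

Suppose that they hold. By (b) and Lemma \ref{lem:second}, on the grid we have $f_1=\sum\rho_{ij}\lambda_{ij}+\sum g_i(\xi_i)$ with $g_i$ valued in $\cR$. In each block keep $m_2$ non-leaders on which $g_i$ is constant. By the choice of $\lambda_{ij}$, the function $f_1$ vanishes on a product of three reduced blocks. On that product Lemma \ref{lem:third} applies, by (b) and (c). By (d), $f_2-R$ has zero third differences, so it is a sum of three functions of two variables. Hence $f_2$ has a zero.

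The grid has bounded size. It thus suffices to show that (a)--(d) hold with positive probability, and with probability $\gg1$ if $T$ avoids the $p_0(x_i)$.

Draw the positions in order. At position $j$, let $T'$ be $T$ together with the places already drawn. The maps $\chi_\xi-\chi_i^*$ in (b), for $\xi$ other than a leader of block $0$, factor through $\cC_{T'}$. Their values on inertia groups show that they are jointly surjective on the kernel of $\cC_{T'}\to\cC_T$, which has bounded order. So for each block there is an element of $\cC_{T'}$ above $\ell_j$ which ensures (b). We require every place in the block to have this Frobenius.

By (D4), condition (c) then holds for each non-leader with probability at least $|\Lambda|^{-|T'\setminus T|}$. Given (c), its cocycle is uniform in a coset of $\cZ_{T'}(\Lambda)$.

For $j=3$ we also need (d). Let $V$ be the direct sum of copies of $\cK$ indexed by the pairs of non-leaders $(\xi_1,\xi_2)$. An element of $V$ gives a cocycle
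\[
b=\sum\kappa_{\xi_1\xi_2}(\cdot,c_{\xi_1}\cup c_{\xi_2}),
\]
which we view as valued in $\Lambda^*$. By (b) and (c), it vanishes at $T$ and at every place drawn. Let $V_0\subset V$ be the subspace on which $b=dy_b$ with $y_b$ unramified outside $T'$, and choose $y_b$ linearly. By (D1), condition (d) on $V_0$ prescribes the differences of the values $\pair1{y_b(\sigma_w)}$ within each block.

Let $h_1,h_2\in\Gamma_K$ be conjugates in $\Gamma$ of the inertia generators at $\xi_1,\xi_2$. Then, for the corresponding $g_1,g_2\in\bar H$,
\[
\pair1{y_b([h_1,h_2])}=\pm\kappa_{\xi_1\xi_2}(a,g_1a,g_2a).
\]
Since $a$ generates $A$ and the forms are invariant, these values detect every non-zero element of $V_0$. So multiplying $\sigma_w$ by commutators of $\Gamma_K$ changes $b\mapsto\pair1{y_b(\sigma_w)}$ by an arbitrary element of $V_0^\vee$, without changing the class in $\cC_{T'}$. Thus (d) on $V_0$ is ensured by a further Frobenius condition, in an extension of bounded degree. By (D2), $\cZ_{T'}(\Lambda)$ surjects onto $(V/V_0)^\vee$. The rest of (d) therefore holds for each $\xi_3$ with probability at least $1/|V|$.

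All the Frobenius conditions are in one extension $F/K$ inside $k_{T'}$: the compositum of the field of $\cC_T$ with a Galois extension of bounded degree. Lemma \ref{lem:linnik} applies to it, and shows that they can be met by distinct places. If $T$ avoids the $p_0(x_i)$, it shows that they are met with probability $\gg1$. This proves $(*)$ and Proposition \ref{prop:lift}. \qed

\section{An upper bound for nilpotent groups}\label{sec:upper}

Let $G$ be nilpotent of class $\nu$ and let $\Theta$ be a type. In this section $L\supset k_n$ is any finite Galois extension of $k$ in $k_S$, and $\Theta_L$ is the preimage of $\Theta$ in $G\times\Gal(L/k)$. Call a place \emph{large} if $q_v>z=\exp((\log B)^\varepsilon)$.

\begin{proposition}\label{prop:upper}
Let $w:\Theta_L\times(N_\Theta\setminus1)\to[0,2]$ be invariant under conjugation by $\Theta_L$, and put $\varpi_w=|\Theta_L|^{-1}\sum w$. Summing over the $\varphi$ for which $\Gamma$ has image $\Theta_L$, we have
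\[
\sum_{\Phi(\varphi)\leq B}\ \prod_{v\text{ large, ramified}}w(\varphi(\sigma_v),\sigma_v|_L,\varphi(\tau_v))\ll_\varepsilon B(\log B)^{\varpi_w-1+(n+1)\varepsilon}.
\]
\end{proposition}

\begin{proof}
\emph{Parametrisation.} Consider the compositum of $L$ and all nilpotent extensions of $k$ of class at most $\nu$ and exponent dividing $n$. Let $\Gamma'_T$ be the Galois group of its largest subextension unramified outside $S\cup T$. Fix finitely many $\rho_i\in\Gamma$ generating $\Gamma'_\emptyset$. The inertia groups outside $S$ lie in the hypercentre, so $\Gamma'_T$ is generated by the $\rho_i$ and arbitrary conjugates of the $\tau_v$, $v\in T$.

Replace each pair $(\sigma_v,\tau_v)$ by an independent Haar-random conjugate. This does not change the sum. Let $F_T$ be the free profinite group on the $\rho_i$ and the $\tau_v$, $v\in T$. Omit the subscript when $T$ consists of all places outside $S$ of norm at most $2B$. Choose independent Haar-random lifts $\tilde\sigma_v\in F$ of the $\sigma_v\in\Gamma'$. The kernel of $F\to\Gamma'$ surjects onto that of $F_T\to\Gamma'_T$. Hence:
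\begin{quote}
$(\dagger)$ Given the conjugates chosen at $T$, the images in $F_T$ of the $\tilde\sigma_u$, $u\notin T$, are independent. Each is a uniform lift of a uniform element of the Frobenius class of $u$ in $\Gamma'_T$.
\end{quote}

An extension $\varphi$ is determined by the images of the $\rho_i$, its ramified places $v_1,\dots,v_h$ outside $S$, and the elements $x_i=\varphi(\tau_{v_i})\in N_\Theta\setminus1$. Any such data define a homomorphism $e:F\to\Theta_L$. We sum over all data, with weight $1/h!$. By the trivial bound we may assume $h\ll\log\log B$.

Fix $h$, the $x_i$, the $e(\rho_i)$ and the places that are not large. Confine the norm of each large place to an interval whose endpoints have ratio $1+1/\log B$. This relaxes $\prod q_{v_i}\leq B$ to at most $2B$.

Call an element \emph{frequent} if it equals $x_i$ for more than $\nu$ large places. For each frequent element, call $\nu$ of these places \emph{sources} and the others \emph{targets}. Fix the remaining $O(1)$ large places. Let $N_1$ be the normal closure of the frequent elements, with lower central series $N_j$. We may assume that $e$ modulo $N_1$ is surjective and factors through $\Gamma'$. This condition involves only the fixed places.

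Let the sources and targets be uniform in their intervals. Let $\pi$ be the probability that the fixed places, together with two independent draws of each source, do not form a regular set. We claim that $(e(\tilde\sigma_u))_u$, with $u$ running over the targets, is uniform on the corresponding power of $\Theta_L$, up to total variation
\begin{equation}\label{eq:tv}
\ll(\log B)^{O(1)}\bigl(\pi+(\log B)^{-U}\bigr)^{2^{-\nu}}.
\end{equation}
The $O(1)$ is independent of $U$. Coincidences between large places have probability $(\log B)^{O(1)}/z$, and will be ignored.

\emph{Proof of the claim.} Modulo $N_1$, the claim follows from regularity and $(\dagger)$. By Fourier expansion on the layers $N_j/N_{j+1}$, it then suffices to bound the mean of $f((e(\tilde\sigma_u))_u)$ for the following functions $f$. We have $|f|\leq1$ and $f(yg)=\psi(y)f(g)$ for tuples $y$ from $N_j$, where $\psi=(\psi_u)$ is a non-trivial tuple of characters of $N_j/N_{j+1}$.

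Choose a target $u_0$ and $j$ distinct sources, numbered $1,\dots,j$, such that $\psi_{u_0}$ is non-trivial on a commutator $[x_1^{g_1},\dots,x_j^{g_j}]$. Only the classes of the $g_i$ modulo $N_1$ matter. So we may take $g_i=e(\tilde g_i)$, with $\tilde g_i$ a word in the $\rho$'s and the inertia generators at the fixed places.

For $I\subset\{1,\dots,j\}$, let $e_I$ be obtained from $e$ by sending $\tau_{v_i}$ to $1$ for $i\in\{1,\dots,j\}\setminus I$. For a function $\phi$ of $I$, put $\partial_i\phi(I)=\phi(I\cup\{i\})\phi(I)^{-1}$. By the Lazard--Leibman theorem (see \cite[\S6]{GT}), the functions whose $l$-fold differences lie in $N_l$, for all $l\geq1$, form a group. This group contains $I\mapsto e_I(\sigma)$ for each generator $\sigma$ of $F$, and hence for every $\sigma$.

Thus $y(\sigma)=\partial_1\cdots\partial_je_I(\sigma)|_{I=\emptyset}$ lies in $N_j$. Also $e(\sigma)$ is $y(\sigma)$ times a word in the $e_I(\sigma)$ with $I$ proper. Apply the same theorem with all other sources and all targets forming one more variable. This shows that they do not affect $y(\sigma)$ modulo $N_{j+1}$.

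Split into $(\log B)^{O(1)}$ cases according to the values $e_I(\tilde\sigma_u)$ for proper $I$. In each case, $f$ is $\prod_u\psi_u(y(\tilde\sigma_u))$ times bounded functions, each of which omits one of $v_1,\dots,v_j$. Apply the Cauchy--Schwarz inequality $j$ times. The $2^j$-th power of the absolute value of the mean is then at most the mean of $\prod_u\Psi_u(\tilde\sigma_u)$. Here $\Psi_u$ is the alternating product of $\psi_u\circ y$ over a random cube $\prod_i\{v_i,v_i'\}$.

Let $T$ consist of the fixed places and those of the cube. Each $\Psi_u$ factors through a quotient of $F_T$ of bounded order. If $T$ is regular, $(\dagger)$ shows that $\tilde\sigma_{u_0}$ is uniform in that quotient up to $(\log B)^{O(1)-U}$, independently of the other targets. Left multiplication by $[\tau_{v_1}^{\tilde g_1},\dots,\tau_{v_j}^{\tilde g_j}]$ affects just one vertex of the cube, and multiplies $\Psi_{u_0}$ by a constant different from $1$. So $\Psi_{u_0}$ has mean zero on the quotient. The claim follows.

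\emph{Summation.} There are $O(1)$ sources, and each interval has $\sum1/q_v\geq(\log B)^{-3}$. By Lemma \ref{lem:regular} and H\"older's inequality, the errors \eqref{eq:tv} contribute $B(\log B)^{O(1)-U/2^\nu}$ in total. This is negligible for large $U$.

In the main term, after summing over the $x_i$, each target has weight at most $\varpi_w$. Each place that is not large has weight at most $n$, and there are $O(1)$ other places. The standard upper bound for sums of multiplicative functions gives
\[
\ll\frac B{\log B}(\log z)^n(\log B)^{\varpi_w}(\log\log B)^{O(1)}.\qedhere
\]
\end{proof}

\section{Proof of results}\label{sec:proofs}

\subsection{A central extension}\label{sec:cover}
Fix a type $\Theta$ with $N_\Theta\neq1$, and admissible homomorphisms $\psi_v:\Gamma_v\to G$, for $v\in S$, compatible with $\Theta$. Write $\varpi=\varpi(\Theta)$. It is positive, since each $(1,1,g)$ is admissible.

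Let $\cD$ consist of the images of the $\psi_v$ and the groups $\langle s,g\rangle$ for admissible triples $(s,\gamma,g)$. Let $\cH\subset\HH^2(G,\QQ/\ZZ)$ consist of the classes vanishing on all $D\in\cD$. Suppose that an extension of type $\Theta$ is everywhere admissible, agrees with the $\psi_v$ up to conjugacy, and has each $D\in\cD$ as a decomposition group. Then $\cH$ is the group in Lemma \ref{lem:knot}.

Choose a cocycle for each $b\in\cH$, and trivialisations on each $D\in\cD$. They can all be taken with values in $\frac1e\ZZ/\ZZ$, where $e$ is any large power of $n$. They define a central extension $\tilde G$ of $G$ by $Z=(\frac1e\ZZ/\ZZ)^{\cH}$, with a splitting over each $D$. We apply \S\ref{sec:lift} with $\tilde N$ the preimage of $N_\Theta$.

For $v\notin S$, the splittings give each ramified admissible $\psi$ compatible with $\Theta$ an admissible lift $\tilde\psi:\Gamma_v\to E$. Consider the projection to $\Delta$ as a lift. Adding $v$ with the marking $\tilde\psi$ changes its pairing by an element $\delta(\psi)\in\HH^3(\Delta;E)^\vee$.

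For $L$ large, $\delta(\psi)$ depends only on $(\psi(\sigma_v),\sigma_v|_L,\psi(\tau_v))$. To see this, let $\psi^0$ be the unramified homomorphism with $\psi^0(\sigma_v)=\tilde\psi(\sigma_v)$. Then $\delta(\psi)(\beta)=\inv_v(\tilde\psi^*t-\psi^{0*}t)$. This cocycle is pulled back from a fixed finite group. Its invariant is found by evaluating $\sigma_v\tau_v\sigma_v^{-1}\tau_v^{-q_v}$ in the corresponding finite extension group, which involves $q_v$ only modulo a fixed power of $m$.

\subsection{Proof of Theorem \ref{thm:lower}}\label{sec:lower}
If $\Theta$ is the full type, let $\varphi_0$ be the trivial homomorphism. Otherwise let $\varphi_0$ be an extension showing that $\Theta$ occurs. Enlarge $S$ to contain its ramified places, and take $\psi_v=\varphi_0|_{\Gamma_v}$.

Since $\HH^2(\Gamma,\QQ/\ZZ)=0$, for $e$ large $\varphi_0$ has a lift $\tilde\varphi_0$ to $\tilde G$. We take it trivial if $\varphi_0$ is. Add its ramified places to $S$. This adds only cyclic groups to $\cD$, and leaves $\cH$ unchanged. Mark $S$ by $\tilde\varphi_0$. The projection to $\Delta$ then has pairing zero, as we may take $c=\tilde\varphi_0^*t$ in \eqref{eq:pairing}.

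By the Chebotarev theorem we can fix the following further marked places: a set of spare places; one place for each admissible triple; and a reserve containing $|\HH^3(\Delta;E)|$ places for each value of $\delta$. Let $T_0$ be any finite set of other places, each marked by some $\tilde\psi$. A suitable subset of the reserve makes the total of the $\delta$'s zero. We obtain an unobstructed lift to $\Delta$.

Apply Proposition \ref{prop:lift} along a chief series from $\tilde N$ through $Z$ to $1$. This gives $\tilde\varphi:\Gamma\to\tilde G$, whose projection $\varphi$ is an everywhere admissible $G$-extension of type $\Theta$. Every $D\in\cD$ is a decomposition group of $\varphi$.

In Lemma \ref{lem:knot} we may take for $\pm\xi_b$ the $b$-th coordinate of $\tilde\varphi:\Gamma_{K_\varphi}\to Z$. For $\alpha\in\cA$, the term $\xi_{b,v}(\rec_v\alpha)$ depends only on the conjugacy class of $\tilde\varphi|_{\Gamma_v}$. It vanishes for $v\notin S$, where $\tilde\varphi$ is admissible. The sum over $S$ is the same as for $\tilde\varphi_0$, so it is zero by the choice of $\varphi_0$. Hence $\cA\subset N_{K_\varphi/k}K_\varphi^*$. In particular the full type occurs.

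It remains to count the $\varphi$. Let $r$ be the number of steps from $\tilde N$ to $Z$. For the later steps we use only existence. Choose small constants $\varepsilon_0<\dots<\varepsilon_{3r-1}$ with large successive ratios. Take $q(T_0)\leq B^{\varepsilon_0}$. For $i<3r$, let $x_i$ run over the powers of $2$ in $[B^{\varepsilon_i},B^{2\varepsilon_i}]$. Let $x_{3r}$ be a small constant times $B/(q(T_0)x_1\cdots x_{3r-1})$.

There are $O(1)$ primes $p_0(x)$ with $B^{\varepsilon_1}\leq x\leq B$. For large $B$ none lies below a fixed place, and we exclude them from all other choices. For each marked $T_0$, Proposition \ref{prop:lift} then gives $\gg B/(q(T_0)\log B)$ homomorphisms to $E/Z$, all with $\Phi(\varphi)\leq B$.

A $G$-extension determines $T_0$. It arises at most $|N_\Theta|^{|T_0|+O(1)}$ times, once for each choice of the images of the $\mathsf x_u$. Let $h(v)$ be $|N_\Theta|^{-1}$ times the number of admissible triples with $\gamma=\sigma_v|_{k_n}$. This is a frobenian function of mean $\varpi$, so
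\[
\Ng(\Theta,B)\gg\frac B{\log B}\sum_{q(T_0)\leq B^{\varepsilon_0}}\prod_{v\in T_0}\frac{h(v)}{q_v}\gg B(\log B)^{\varpi-1}.\tag*{\qed}
\]

\subsection{Proof of Theorem \ref{thm:existence}}
We may assume $G\neq1$. Run the construction of \S\ref{sec:lower} for the full type, with $T_0=\emptyset$. The markings at $S$ are trivial, so $S$ splits completely.

For given $G$ there are finitely many possibilities for $\cD$, and we fix $\tilde G$ for each. By Kummer theory, $\Delta$ is a subgroup of index at most $m^r$ in the topologically finitely generated group $\mu_m^r\rtimes\Gal(k(\mu)/k)$. So there are finitely many possibilities for the group-theoretic data, and all constants depend only on $(k,G,r)$.

The number of fixed places outside $S$ is bounded. By Lemma \ref{lem:linnik} for $L/k$, they can be chosen with norm $q(S)^{O(1)}$. Each application of Proposition \ref{prop:lift} adds three places of norm $q(S)^{O(1)}$. \qed

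\subsection{Proof of Theorem \ref{thm:global}}
Fix $\Theta$ and $(\psi_v)_{v\in S}$ as in \S\ref{sec:cover}. Let $\mathcal F$ be the set of everywhere admissible extensions of type $\Theta$ which are $N_\Theta$-conjugate to $\psi_v$ at each $v\in S$, and whose ramified places outside $S$ have product of norms at most $B$.

It suffices to show that $(c+o(1))B(\log B)^{\varpi-1}$ members of $\mathcal F$ have $\cA$ among their global norms, for some $c\geq0$. We can then rescale $B$ by the local factors at $S$, and sum over the finitely many classes of $(\psi_v)$. The total constant is positive by Theorem \ref{thm:lower}.

\subsubsection{Typical extensions}
Let $\cT$ be a conjugation-invariant set of admissible triples for $\Theta_L$. Let $d_\cT(\varphi)$ count the large places whose triple lies in $\cT$. Apply Proposition \ref{prop:upper} with $w=1\pm\sqrt\varepsilon$ on $\cT$, with $w=1$ on the other admissible triples, and with $w=0$ elsewhere. For any fixed $C$ this shows that
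\begin{equation}\label{eq:typical}
d_\cT(\varphi)=\bigl(|\cT|/|\Theta_L|+O_C(\sqrt\varepsilon)\bigr)\log\log B,
\end{equation}
with $O(B(\log B)^{\varpi-1-C\varepsilon})$ exceptions.

Use this first with $k_n$ in place of $L$. Outside the exceptions, every $D\in\cD$ is a decomposition group, and the inertia groups outside $S$ generate $N_\Theta$. The image of $\Gamma$ is then $\Theta_L$, so \eqref{eq:typical} holds for $L$ as well.

Choose a series $N_\Theta=N_0\supset\dots\supset N_r=1$, central in $G$, with factors of prime order. Let $d_j=d_{\cT_j}$, where $\cT_j$ consists of the triples $(s,1,g)$ with $g\in N_{j-1}\setminus N_j$ and $s\in\langle g\rangle$. We shall count with the weight $d_1\cdots d_r$. The exceptions remain negligible with this weight, by the Cauchy--Schwarz inequality and Proposition \ref{prop:upper} with $w=1+\varepsilon$ on admissible triples.

\subsubsection{The norm condition}
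Mark $S$ and all ramified places using the splittings of \S\ref{sec:cover}. The $b$-th coordinate of $Z$ and the Kummer class of $\alpha\in\cA$ define an element $x\in\HH^1(\Delta,\Hom(Z,\mu))$. As in \eqref{eq:betax}, it gives a class $\beta_x\in\HH^3(E/Z;E)$.

Write the pullback to $\Gamma$ of the cocycle $b$ as $dy$, with $y$ valued in $\QQ/\ZZ$. Then $y$ restricts to $\pm\xi_b$, and its difference with the local trivialisation is $\pm\xi_{b,v}$. Using $y\cup\alpha$ as global cochain in \eqref{eq:pairing}, we find
\[
\pair\varphi{\beta_x}=\pm\sum_v\xi_{b,v}(\rec_v\alpha).
\]
By Lemma \ref{lem:knot}, for typical $\varphi$ the norm condition is detected by averaging $\mathbf e(\pair\varphi\beta)$ over the group generated by these $\beta_x$. So we need to evaluate
\[
\Sigma(\beta)=\sum_{\varphi\in\mathcal F}\mathbf e(\pair\varphi\beta)\,d_1(\varphi)\cdots d_r(\varphi).
\]
Write each $d_j$ as a sum over places $w_j$, and let $T$ be the set of the other ramified places outside $S$. Extend $\varphi$ in all ways with $\mathsf x_u\mapsto N_\Theta$ for $u\in S\cup T$ and $\mathsf x_{w_j}\mapsto N_j$, subject to agreeing with the $\psi_v$ at $S$. Up to a fixed positive factor, $\Sigma(\beta)$ is then a sum over lifts to $E/Z$, with weight $|N_\Theta|^{-|T|}$.

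\subsubsection{Summing over one layer}
Let $H$ and $\bar H$ be the quotients of $E/Z$ by $N_j$ and $N_{j-1}$, and let $A=N_{j-1}/N_j$. Fix a lift $\bar\varphi$ to $\bar H$ on $T_j=S\cup T\cup\{w_1,\dots,w_{j-1}\}$. It surjects onto $\bar H_L$, so (D1)--(D5) apply. We claim that if $T_j\setminus S$ is regular, then for $\beta\in\HH^3(H;E)$ and $z\leq x\leq B$,
\begin{equation}\label{eq:layer}
\sum_{z<q_{w_j}\leq x}\ \sum_{\varphi}\mathbf e(\pair\varphi\beta)=c_j\int_z^x\frac{dt}{\log t}\sum_{\bar\beta\mapsto\beta}\mathbf e(\pair{\bar\varphi}{\bar\beta})+O\Bigl(\frac{C^{|T|}x}{(\log B)^U}\Bigr).
\end{equation}
The inner sum on the left is over lifts above $\bar\varphi$, with a marking of the kind $\cT_j$ at $w_j$. On the right, $\bar\beta\in\HH^3(\bar H;E)$, and $c_j>0$ is independent of $T_j$, $\bar\varphi$ and $\beta$.

If $\omega|_A$ is non-trivial, there is no $\bar\beta$, and the sum over markings at $w_j$ vanishes by Lemma \ref{lem:cyclic}. If $o$ is non-zero on $\HH^1(\bar H_L,A^*)$, there is no $\varphi$, and the sum over $\bar\beta$ vanishes by \eqref{eq:betax}. So assume neither.

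Then some $\varphi_0$ as in (D5) exists. Since $\HH^2(A,\mu)=0$, the class $\beta$ is linear, and \eqref{eq:twist} applies. We take $\omega$ inflated from $\bar H$ if some $\bar\beta$ exists. By (D2), the sum over $\varphi$ vanishes unless $\bar\varphi^*b=dy$ with $y$ unramified outside $T_j$. By (D1) and (D3)--(D5), the sum over the homomorphisms with $\varphi(\tau_{w_j})=a$ equals
\[
\frac{|A|}{|\HH^0(\Gamma,A^*)|}\sum_y\mathbf e\Bigl(\pair{\varphi_0}\beta-\sum_{v\notin T_j}\pair{\varphi_0(\tau_v)}{y(\sigma_v)}+\pair a{y(\sigma_{w_j})}\Bigr).
\]
Here $y$ runs over the solutions on $\Gamma_{T_j}$, modulo coboundaries. As $A^*\cong\mu_p$, there are $O(p^{|T|})$ of them. Each homomorphism has the same number of markings at $w_j$.

Now sum over $a\neq0$ and over the $w_j$ split in $K$. By regularity, the terms with $y|_{\Gamma_K}\neq0$ go into the error. A term with $y|_{\Gamma_K}=0$ exists only if $b$ is a coboundary on $\bar H_L$, and then some $\bar\beta$ exists by \S\ref{sec:linear}. In that case the remaining $y$ run over $\HH^1(\bar H_L,A^*)$, and the summand is $\mathbf e(\pair{\bar\varphi}{\bar\beta\pm\beta_y})$. Since $\HH^2(A,\mu)=0$, for $L$ large the $\beta_y$ cover the kernel of $\HH^3(\bar H;E)\to\HH^3(H;E)$ uniformly. This proves \eqref{eq:layer}.

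\subsubsection{Conclusion}
Apply \eqref{eq:layer} for $j=r,\dots,1$, with partial summation. There are $O(C^{|T|})$ lifts on each $T_j$, so Lemma \ref{lem:regular} disposes of the sets that are not regular. Up to $O(B(\log B)^{O(1)-U})$, the sum $\Sigma(\beta)$ is a fixed linear combination, over the $\beta_0\in\HH^3(\Delta;E)$ mapping to $\beta$, of the integrals
\[
\int_{t_1,\dots,t_r>z}\ \sum_{q(T)\leq B/(t_1\cdots t_r)}\ \prod_{v\in T}h_{\beta_0}(v)\ \prod_{j}\frac{dt_j}{\log t_j}.
\]
Here $h_{\beta_0}(v)=|N_\Theta|^{-1}\sum_\psi\mathbf e(\delta(\psi)(\beta_0))$, summed over the ramified admissible $\psi$ compatible with $\Theta$.

By \S\ref{sec:cover}, $h_{\beta_0}$ is frobenian, and $|h_{\beta_0}|\leq h$. Its mean therefore equals $\varpi$ or has smaller real part. The Selberg--Delange method (\cite[Prop.~2.3]{FLN} and \cite[Thm.~II.5.2]{Ten}) gives
\[
\sum_{q(T)\leq X}\prod_{v\in T}h_{\beta_0}(v)=(c_{\beta_0}+o(1))X(\log X)^{\varpi-1},
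\]
where $c_{\beta_0}$ may be zero. Since $\varpi>0$, for any fixed $\epsilon>0$ the range where some $t_j>B^\epsilon$ contributes $O_\epsilon(B(\log B)^{\varpi-1}(\log\log B)^{r-1})$. Hence
\[
\Sigma(\beta)=(c(\beta)+o(1))B(\log B)^{\varpi-1}\bigl((1-\varepsilon)\log\log B\bigr)^r,
\]
with $c(\beta)$ independent of $\varepsilon$.

Average over $\beta$, and remove the weight using \eqref{eq:typical}. The number of $\varphi\in\mathcal F$ with $\cA\subset N_{K_\varphi/k}K_\varphi^*$ is then $(c+O(\sqrt\varepsilon)+o(1))B(\log B)^{\varpi-1}$, with $c$ independent of $\varepsilon$. Letting $\varepsilon\to0$ finishes the proof. \qed

\end{document}
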